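\documentclass[final, reqno, 11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\les}{\lesssim}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\dd}{\,d}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\title[Ionization by Brownian motion]{Complete Ionization of Coulomb Systems by Brownian Motion}
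\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that Brownian motion of the nuclei, however weak, strips every atom and molecule of all its electrons, in the time-averaged sense of the RAGE theorem. For hydrogen we prove almost sure asymptotic completeness. We also prove it for any number of particles when the moving potentials are short-range, with no decay or spectral assumption on the other interactions.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}

Consider $N$ electrons in $\R^3$ in the field of finitely many nuclei that perform Brownian motion:
\be\label{eq}
i\partial_t\psi=H(t)\psi,\qquad \psi(0)=f\in L^2,
\ee
where
\be\label{mol}
H(t)=-\tfrac12\Delta-\sum_{j,a}\frac{Z_a}{|x_j-R_a(t)|}+\sum_{i<j}\frac1{|x_i-x_j|},\qquad R_a(t)=y_a+\sigma_aB_t.
\ee
Here $B_t$ is a standard Brownian motion in $\R^m$ and the $\sigma_a$ are linear maps. We say that $\sigma:\R^m\to\R^d$ has \emph{amplitude} $\alpha\ge0$ if $\sigma\sigma^*=\alpha^2I$. The nuclei may thus move together or independently.

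The question behind the work of Beceanu and Soffer \cite{BS1} is whether random motion destroys binding. They proved averaged Strichartz estimates for one particle, a potential in $L^{3/2,1}$, and large amplitude. We answer the question for the physical Hamiltonian \eqref{mol}, at every positive amplitude.

The mechanism is entropy. A system that stays close to a Brownian center has to record its path, and unitary evolution cannot erase the record. We show that entropy is produced at least at the rate $\alpha^2(\text{distance})^{-2}$. But the phase space volume accessible to finitely many particles grows only polynomially, so the entropy at time $T$ is $O(\log T)$.

This argument applies to a much larger class than \eqref{mol}. Let $d\ge3$, $x=(x_1,\dots,x_N)\in\R^{Nd}$, and
\be\label{gen}
H(t)=-\tfrac12\Delta+\sum_kV_k(t,\pi_kx-\sigma_kB_t).
\ee
The sum is finite, $\sigma_k$ has amplitude $\alpha_k\ge0$, and each $\pi_k$ is a \emph{coordinate map}, that is, $x\mapsto x_j$ or $x\mapsto x_i-x_j$ with $i\ne j$.

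Fix $d/2<q<\infty$ and $0<\delta\le1$, and let $Y=L^q(\R^d)+L^\infty(\R^d)$. A real Borel function $V$ on $[0,\infty)\times\R^d$ is \emph{admissible} if
$$
\|V\|_{\mc A}:=\sup_t\|V(t)\|_Y+\sup_{t,\,y\ne0}|y|^{-\delta}\|V(t,\cdot+y)-V(t)\|_Y<\infty.
$$
All $V_k$ are assumed admissible. This requires no smallness, no decay, and no regularity in time. Bounded H\"older functions are admissible, and so is the Coulomb potential in $\R^3$, with $q=2$ and $\delta=1/2$. Along every path, \eqref{gen} generates a unitary propagator $U(t,s)$; see the appendix. We write $U(t)=U(t,0)$.

\subsection{Local decay and ionization}
Let $\|W\|_*=\sup_t\|W(t)\|_{L^{d/2,\infty}}$. The main example of a weight in the next theorem is $W(y)=\la y\ra^{-2}$.

\begin{theorem}\label{T1}
Let $\psi$ solve \eqref{eq} with the Hamiltonian \eqref{gen}. Let $W\ge0$ be admissible with $\|W\|_*<\infty$, let $\pi$ be a coordinate map, and let $\sigma$ have amplitude $\alpha>0$. Then for all $f\in L^2$ and $T\ge2$
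\be\label{decay}
\E\int_0^T\!\!\int W(t,\pi x-\sigma B_t)|\psi(t,x)|^2\dd x\dd t\le C\big(1+\alpha^{-2}\log T\big)\|f\|^2.
\ee
The constant depends only on $N,d,m,q,\delta$ and on an upper bound for $\sum_k\|V_k\|_{\mc A}+\|W\|_{\mc A}+\|W\|_*$.
\end{theorem}

\begin{corollary}\label{C}
In \eqref{mol}, let $N$ and the charges $Z_a$ be arbitrary and let every $\sigma_a$ have amplitude at least $\alpha>0$. Let $\chi_{t,R}$ be the indicator of the set where some electron is within distance $R$ of some nucleus at time $t$. Then for $R\ge1$ and $T\ge2$
$$
\E\int_0^T\|\chi_{t,R}\psi(t)\|^2\dd t\le CR^2(1+\alpha^{-2}\log T)\|f\|^2.
$$
Along almost every path, for all $f\in L^2$ and all $0\le\gamma<1/2$,
$$
\lim_{T\to\infty}\frac1T\int_0^T\|\chi_{t,T^\gamma}\psi(t)\|^2\dd t=0.
$$
\end{corollary}

Thus all the electrons leave, not just one. Since $f$ is arbitrary, this covers any statistics.

\subsection{Asymptotic completeness}
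Corollary \ref{C} still allows an electron to climb through higher and higher Rydberg states without ever becoming free. For hydrogen we rule this out. For $t\ge1$ and $p=-i\nabla$, Dollard's modified free evolution is
$$
U_D(t)=\exp\big(-itp^2/2+iZ|p|^{-1}\log t\big).
$$

\begin{theorem}\label{T2}
Let $H(t)=-\frac12\Delta-Z|x-\alpha B_t|^{-1}$ on $\R^3$, with any $Z\in\R$ and $\alpha>0$. Almost surely, $U(t)^*U_D(t)$ converges strongly to a unitary operator. That is, along almost every path, every $f\in L^2$ has an $f_+\in L^2$ such that
$$
\lim_{t\to\infty}\|U(t)f-U_D(t)f_+\|=0,
$$
and every $f_+$ occurs.
\end{theorem}

For short-range moving potentials we obtain completeness for all $N$ and in any background. Let $U_0$ be the deterministic propagator obtained by deleting from \eqref{gen} all terms with $\alpha_k>0$.

\begin{theorem}\label{T3}
In \eqref{gen}, assume that each $V_k$ with $\alpha_k>0$ belongs to $L^\infty_tL^{q_0}$ for some $1\le q_0<d/2$. Then, almost surely, $U_0(t)^*U(t)$ converges strongly to a unitary operator $f\mapsto f_+$. For some $\epsilon>0$ and all $T\ge1$,
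$$
\E\sup_{t\ge T}\|U(t)f-U_0(t)f_+\|^2\le CT^{-\epsilon}\|f\|^2.
$$
If the weight $W$ of Theorem \ref{T1} also belongs to $L^\infty_tL^{q_0}$, then the left side of \eqref{decay} is at most $C\|f\|^2$, uniformly in $T$.
\end{theorem}

The background may contain Coulomb interactions, periodic or disordered media, and time-dependent fields. Whatever long-time asymptotics $U_0$ has, $U$ inherits them. Decay like $|y|^{-2-\epsilon}$ suffices for the moving potentials. Both this exponent and the logarithm in \eqref{decay} are sharp; see Remark \ref{sharp}.

For \eqref{mol} with several electrons or nuclei, we prove ionization only in time average. Asymptotic completeness is not established in that case.

\subsection{History of the problem}
Pillet \cite{Pil1}, \cite{Pil2} introduced the Markovian framework and proved almost sure completeness for one particle in a confined short-range random potential. Cheremshantsev proved it for one particle and a potential in Brownian motion in $\R^3$, first with decay $|x|^{-7/2-\epsilon}$ \cite{Che1} and then, as reported in \cite{BS1}, with decay of order $|x|^{-5/2}$ \cite{Che2}. After \cite{BS1}, Beceanu and Soffer \cite{BS2} obtained dispersive estimates for one particle in $L^1\cap L^\infty$ potentials driven by a Markov process on a compact space. The results of \cite{Che1}, \cite{BS1}, \cite{BS2} do not need the fractional regularity that we assume.

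Costin, Lebowitz and Tanveer \cite{CLT} proved complete ionization of hydrogen by a class of time-periodic forcings of arbitrary size. Yajima \cite{Yaj2} proved $N$-body completeness for small time-dependent potentials. We know of no earlier completeness theorem for a Coulomb potential in random motion, and of no earlier ionization or completeness theorem for several interacting particles in that setting.

Several of our tools are borrowed. Conditioning the density matrix on the present state of the noise is Pillet's device. The relation between entropy production and Fisher information is de Bruijn's identity; see \cite{Spo}, \cite{KS} for quantum versions. Playing entropy against a moment bound goes back to Nash \cite{Nash}. Section \ref{S3} uses the pairing argument of Kato's smoothness theory \cite{Kato}. Section \ref{S4} uses analytic functions of the dilation generator, as in Soffer \cite{Sof}, and the Lieb--Thirring inequality \cite{LT}. Section \ref{S5} adapts standard deterministic methods: the decomposition of Enss \cite{Ens}, the threshold scale $t^{2/3}$ of Derezi\'nski \cite{Der}, and the theory of time-decaying potentials in \cite[Chapter 3]{DG}.

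\subsection{Notations}
$\|\cdot\|$ is the $L^2$ norm or the operator norm, and $\|\cdot\|_{\HS}$ is the Hilbert--Schmidt norm. We set $n=Nd$.

We write $a\les b$ for $a\le Cb$, and $O(T^{-\infty})$ for a quantity that is $O(T^{-j})$ for every $j$.

$\mc F_t$ is the Brownian filtration. For a random vector, $\Var\psi=\E\|\psi-\E\psi\|^2$. The entropy of a density matrix is $S(\rho)=-\tr\rho\log\rho$.

\section{Entropy and local decay}\label{S2}

For $z=(y,\xi)\in\R^{2n}$, let $G_z=e^{i(\xi\cdot x-y\cdot p)}$ and
$$
G_z(t)=e^{-itp^2/2}G_ze^{itp^2/2}=G_{(y+t\xi,\xi)}.
$$
By Galilean covariance, $U^z(t):=G_z(t)^*U(t)G_z$ is the propagator for the potentials $V_k(t,\cdot+\pi_k(y+t\xi))$. These have the same $\mc A$ norms as the $V_k$. By Lemma \ref{A1}, where the Strichartz norm $X(I)$ is defined,
\be\label{gal}
\|U^z(\cdot)f-U(\cdot)f\|_{X(I)}\les T^2|z|^\delta\|f\|\qquad(T\ge1,\ I\subset[0,T],\ |I|\le1).
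\ee

We measure localization in phase space by the form sum $\mc N=1+|x|^\delta+|p|^\delta$ and by
$$
[f]=\|f\|+\sup_{z\ne0}|z|^{-\delta}\|G_zf-f\|\les\|f\|+\|xf\|+\|pf\|.
$$

\begin{lemma}\label{moment}
With any Borel path in place of $B$, for $T\ge1$ and $0\le t\le T$,
$$
\la\psi(t),\mc N\psi(t)\ra\les T^6[f]^2.
$$
The constant does not depend on the path.
\end{lemma}
\begin{proof}
Translating along a path preserves $\|V\|_{\mc A}$, so \eqref{gal} is uniform over paths. Since $G_z(t)^*\psi(t)=U^z(t)G_z^*f$, we have $\|G_z(t)^*\psi(t)-\psi(t)\|\les T^2|z|^\delta[f]$. As $|z|\le2T|(y+t\xi,\xi)|$, this gives $[\psi(t)]\les T^3[f]$. Finally,
$$
\la g,|p|^\delta g\ra=c\int_{\R^n}\|g(\cdot+y)-g\|^2|y|^{-n-\delta}\dd y\les[g]^2,
$$
and the same holds for $|x|^\delta$ by the Fourier transform.
\end{proof}

\begin{lemma}\label{upper}
For a random unit vector $\psi\in L^2(\R^n)$ and $\Lambda\ge2$,
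$$
S\big(\E|\psi\ra\la\psi|\big)\les\log\Lambda\cdot\Var\psi+\Lambda^{-1}\E\la\psi,\mc N\psi\ra.
$$
\end{lemma}
\begin{proof}
Suppose that $\mc N\le a$ on a subspace and let $R^\delta=16a$. On that subspace $\|\one_{|x|\le R}\one_{|p|\le R}g\|\ge\|g\|/2$, so its dimension is at most $4\|\one_{|x|\le R}\one_{|p|\le R}\|_{\HS}^2\les R^{2n}$. Hence the $j$-th eigenvalue of $\mc N$ is at least $cj^\nu$, where $\nu=\delta/(2n)$.

Let $\lambda_1\ge\lambda_2\ge\dots$ be the eigenvalues of $\E|\psi\ra\la\psi|$. The min-max principle gives
$$
\sum_j\lambda_jj^\nu\les\E\la\psi,\mc N\psi\ra,\qquad \lambda_1\ge\|\E\psi\|^2=1-\Var\psi.
$$
We have $-\lambda_1\log\lambda_1\le1-\lambda_1$. For $j\ge2$, the inequality $\log s\le s$ gives
$$
-\lambda_j\log\lambda_j\le\lambda_j\log(\Lambda j^2)+\frac1{\Lambda j^2},\qquad \nu\log j\le\log\Lambda+\frac{j^\nu}\Lambda.
$$
Sum over $j$, using $\sum_{j\ge2}\lambda_j\le\Var\psi$ and $\mc N\ge1$.
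\end{proof}

Next comes a Hardy inequality in the position of the Brownian motion. This is where $d\ge3$ is needed.

\begin{lemma}\label{hardy}
Let $w\ge0$ on $\R^d$, let $\sigma$ have amplitude $\alpha>0$, and let $t>0$. Let $F$ map $\R^m$ into the Hilbert--Schmidt operators on $L^2(\R^n)$, with $F(B_t)$ and $\nabla F(B_t)$ square integrable. Then
\begin{multline*}
\E\|w(\pi x-\sigma B_t)^{1/2}F(B_t)\|_{\HS}^2\le C\alpha^{-2}\|w\|_{L^{d/2,\infty}}\E\|\nabla F(B_t)\|_{\HS}^2\\
+2\|\E F(B_t)\|_{\HS}^2\,\sup_y\E w(y-\sigma B_t).
\end{multline*}
\end{lemma}
\begin{proof}
It suffices to treat scalar $F$, with $\pi x$ replaced by a fixed $y$. One then applies this to the kernel $F(b;x,x')$ and integrates in $x,x'$.

Let $F_0=F-\E F(B_t)$, let $g$ be the density of $B_t$, and set $u=F_0\sqrt g$. The embedding $\dot H^1(\R^d)\subset L^{2d/(d-2),2}$, in the $d$ variables orthogonal to $\ker\sigma$, gives
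$$
\int w(y-\sigma b)|u(b)|^2\dd b\les\alpha^{-2}\|w\|_{L^{d/2,\infty}}\int|\nabla u|^2\dd b.
$$
By integration by parts and the Gaussian Poincar\'e inequality,
$$
\int|\nabla u|^2=\E|\nabla F|^2+\E\Big[\Big(\frac m{2t}-\frac{|B_t|^2}{4t^2}\Big)|F_0|^2\Big]\le\Big(1+\frac m2\Big)\E|\nabla F|^2.
$$
Now use $|F|^2\le2|F_0|^2+2|\E F|^2$.
\end{proof}

For $W,\pi,\sigma$ as in Theorem \ref{T1}, $T\ge2$, and $0\le T_0<T$, define
$$
Q(f)=\E\int_{T_0}^T\la\psi(t),W(t,\pi x-\sigma B_t)\psi(t)\ra\dd t,\qquad \omega(t)=\sup_y\E W(t,y-\sigma B_t).
$$

\begin{lemma}\label{production}
If $[f]<\infty$ and $\Lambda\ge2$, then
\be\label{prod}
Q(f)\le C\alpha^{-2}\big(\log\Lambda\cdot\Var\psi(T)+\Lambda^{-1}T^6[f]^2\big)+4\|f\|^2\int_{T_0}^T\omega(t)\dd t.
\ee
\end{lemma}
\begin{proof}
We may take $\|f\|=1$ and, by monotone convergence, $W$ bounded.

We use the following form of concavity. If $\rho$ is a random density matrix whose mean $\bar\rho$ has finite entropy, then
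\be\label{klein}
S(\bar\rho)-\E S(\rho)=\E\tr\rho(\log\rho-\log\bar\rho)\ge\E\|\sqrt\rho-\sqrt{\bar\rho}\|_{\HS}^2.
\ee
To see the inequality, let $(\lambda_i,e_i)$ and $(\mu_k,e'_k)$ be eigenbases of $\rho$ and $\bar\rho$, and sum
$$
\lambda_i\log(\lambda_i/\mu_k)-\lambda_i+\mu_k\ge(\sqrt{\lambda_i}-\sqrt{\mu_k})^2
$$
with the weights $|\la e_i,e_k'\ra|^2$.

Let $h=T/J$ and $t_j=jh$. Let $\psi^h$ solve the equation with $B_t$ replaced by $B_{t_{j-1}}$ on $[t_{j-1},t_j)$. By Lemma \ref{A1}, $\psi^h\to\psi$ in $C([0,T];L^2)$ along every continuous path as $J\to\infty$. With $\Pi_j=|\psi^h(t_j)\ra\la\psi^h(t_j)|$, define
$$
\rho_j=\E[\Pi_j\mid B_{t_j}],\qquad \rho_j^-=\E[\Pi_j\mid B_{t_{j-1}}].
$$
Their entropies are bounded, by Lemmas \ref{moment} and \ref{upper}.

The evolution from $t_{j-1}$ to $t_j$ depends only on $B_{t_{j-1}}$. Hence $\rho_j^-$ is unitarily equivalent to $\rho_{j-1}$ and has the same entropy. Also, $\Pi_j$ is $\mc F_{t_{j-1}}$-measurable, so the Markov property gives $\rho_j=\E[\rho_j^-\mid B_{t_j}]$. Set
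$$
\varepsilon_j=\E S(\rho_j)-\E S(\rho_{j-1}),\qquad F_j(B_{t_j})=\E\big[(\rho_j^-)^{1/2}\,\big|\,B_{t_j}\big].
$$
Applying \eqref{klein} conditionally on $B_{t_j}$, and then orthogonality, we get
\be\label{split}
\varepsilon_j\ge\E\|(\rho_j^-)^{1/2}-F_j(B_{t_j})\|_{\HS}^2+\E\|F_j(B_{t_j})-\rho_j^{1/2}\|_{\HS}^2.
\ee

Expand $(\rho_j^-)^{1/2}$ in Hermite polynomials of $B_{t_{j-1}}$ and let $c_\nu$ be the mean square norm of the part of degree $\nu$. Put $\theta=t_{j-1}/t_j$. By Mehler's formula, the first term on the right of \eqref{split} equals $\sum_\nu(1-\theta^\nu)c_\nu$, while
$$
h\,\E\|\nabla F_j(B_{t_j})\|_{\HS}^2=\sum_\nu\nu(1-\theta)\theta^\nu c_\nu\le\sum_\nu(1-\theta^\nu)c_\nu\le\varepsilon_j.
$$
For $j=1$ the function $F_j$ is constant and this is trivial.

Let $t\in(t_{j-1},t_j]$ and $w=W(t,\pi x-\sigma B_{t_j})$. Since $t\le t_j$, we have $\sup_y\E W(t,y-\sigma B_{t_j})\le\omega(t)$. Also $\|F_j\|_{\HS}\le1$. By \eqref{split} and Lemma \ref{hardy},
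\begin{align*}
\E\la\psi^h(t_j),w\psi^h(t_j)\ra=\E\|w^{1/2}\rho_j^{1/2}\|_{\HS}^2
&\le2\|W\|_\infty\varepsilon_j+2\E\|w^{1/2}F_j(B_{t_j})\|_{\HS}^2\\
&\le\big(2\|W\|_\infty+C\alpha^{-2}h^{-1}\big)\varepsilon_j+4\omega(t).
\end{align*}
Integrate over $t\in[T_0,T]$. As $h\to0$, the left side tends to $Q(f)$ by dominated convergence. The right side is at most
$$
\big(2h\|W\|_\infty+C\alpha^{-2}\big)\sum_j\varepsilon_j+4\int_{T_0}^T\omega(t)\dd t.
$$
The sum telescopes to $\E S(\rho_J)\le S(\E\Pi_J)$. Bound this by Lemmas \ref{upper} and \ref{moment}, and let $h\to0$.
\end{proof}

We now remove the localization of the data. The resulting uniformity is essential in Sections \ref{S3} and \ref{S4}.

\begin{proposition}\label{key}
For every $f\in L^2$,
$$
Q(f)\le C\alpha^{-2}\log T\cdot\Var\psi(T)+\Big(4\int_{T_0}^T\omega(t)\dd t+\frac{C(1+\alpha^{-2})}T\Big)\|f\|^2,
$$
with $C$ as in Theorem \ref{T1}.
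\end{proposition}
\begin{proof}
Let $Q'(f)=\Var\psi(T)$. Both $Q$ and $Q'$ are bounded quadratic forms. Replacing $f$ by $G_zf$ in either one amounts to replacing $U$ by $U^z$ and $W$ by $W(t,\cdot+\pi(y+t\xi))$. This changes neither $\omega$ nor any of the norms. Therefore \eqref{prod} holds with $[G_z^*f]$ in place of $[f]$, for any $z$. Moreover, by \eqref{gal} and \eqref{holder},
\be\label{cont}
|Q(G_zf)-Q(f)|+|Q'(G_zf)-Q'(f)|\les T^3|z|^\delta\|f\|^2.
\ee

For $L\ge1$, let $\varphi(x)=ce^{-|x|^2/L^2}$ with $\|\varphi\|=1$, and set
$$
f_z=\varphi(x-y)\varphi(p-\xi)f,\qquad z=(y,\xi).
$$
By Plancherel's theorem in $y$ and $\xi$, every bounded quadratic form $\mathfrak q$ satisfies
$$
\int\mathfrak q(f_z)\dd z=\int\mathfrak q(G_zf)\dd\mu(z),
$$
where $\mu=|\hat\varphi|^2\otimes|\hat\varphi|^2$ is a Gaussian probability measure of width comparable to $1/L$. Furthermore,
$$
\int[G_z^*f_z]^2\dd z\les\int\big(\|f_z\|^2+\|(x-y)f_z\|^2+\|(p-\xi)f_z\|^2\big)\dd z\les L^2\|f\|^2.
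$$
Apply \eqref{prod} to $f_z$, integrate in $z$, and use \eqref{cont}. For $\|f\|=1$ we obtain
$$
Q(f)\le C\alpha^{-2}\Big(\big(Q'(f)+T^3L^{-\delta}\big)\log\Lambda+\frac{T^6L^2}\Lambda\Big)+4\int_{T_0}^T\omega+CT^3L^{-\delta}.
$$
Choose $L^\delta=T^5$ and $\Lambda=T^7L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The interval $[0,1]$ contributes at most $C\|f\|^2$, by \eqref{holder} and Lemma \ref{A1}. On $[1,T]$ apply Proposition \ref{key}. We have $\Var\psi(T)\le\|f\|^2$, and $\omega(t)\les\|W\|_*/(\alpha^2t)$ by H\"older's inequality in Lorentz spaces.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
The first claim follows from $\one_{|y|\le R}\le2R^2\la y\ra^{-2}$. For fixed $f$ and $\gamma<1/2$, the time average in the second claim then has expectation $O(T^{2\gamma-1}\log T)$. This is summable over $T=2^j$, so the average tends to zero almost surely along that sequence, and by monotonicity along all $T$. Take $\gamma$ rational and $f$ in a countable dense set. Unitarity extends the conclusion to all $f$.
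\end{proof}

\section{Wave operators for short-range moving potentials}\label{S3}

\begin{proof}[Proof of Theorem \ref{T3}]
An admissible function in $L^\infty_tL^{q_0}$ lies in $L^\infty_tL^s$ for $q_0\le s\le q$. We may therefore assume that $d/(2q_0)=1+2\eta$ with $0<\eta<1/2$, and we may use $|V_k|$ as a weight in Theorem \ref{T1} whenever $\alpha_k>0$. Let $\|f\|=1$ and
$$
w_t(x)=\sum_{k:\,\alpha_k>0}|V_k(t,\pi_kx-\sigma_kB_t)|.
$$

Conditionally on $\mc F_s$, the equation after time $s$ is again of the form \eqref{gen}, with the same norms. So for every $\mc F_s$-measurable unit vector $\phi$ and all $T\ge\max(s,2)$,
\be\label{a}
\int_s^T\E\|w_t^{1/2}U(t,s)\phi\|^2\dd t\les\log T.
\ee
On the other hand, $U_0(t,s)\phi$ is independent of $B_t-B_s$. By H\"older's inequality,
\be\label{b}
\E\|w_t^{1/2}U_0(t,s)\phi\|^2\les(t-s)^{-1-2\eta}.
\ee
By unitarity and \eqref{pair},
\be\label{kato}
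\sup_{t\ge s}\|U(t,s)\phi-U_0(t,s)\phi\|^2\le2\int_s^\infty\|w_t^{1/2}U(t,s)\phi\|\,\|w_t^{1/2}U_0(t,s)\phi\|\dd t.
\ee

First take $\phi=\psi(s)$. Let $\Phi(t)=U_0(t)^*\psi(t)$ and $a(t)^2=\E\|w_t^{1/2}\psi(t)\|^2$. Then
$$
\E\sup_{t\ge s}\|\Phi(t)-\Phi(s)\|^2\les\int_s^\infty a(t)(t-s)^{-1/2-\eta}\dd t.
$$
Average over $s\in[T/2,T]$, where $T\ge4$. Then apply Cauchy--Schwarz and \eqref{a} on dyadic intervals. This gives
\be\label{cauchy}
\E\sup_{t,t'\ge T}\|\Phi(t)-\Phi(t')\|^2\les\int_{T/2}^\infty a(t)t^{-1/2-\eta}\dd t\les T^{-\eta}(\log T)^{1/2}.
\ee
The supremum decreases with $T$. Hence $\Phi(t)$ converges almost surely, at the stated rate.

Next take $\phi=U_0(s)f$ in \eqref{kato}. Now \eqref{b} holds with $t$ in place of $t-s$. Together with \eqref{a}, this gives, for $s\ge2$,
$$
\E\sup_{t\ge s}\|U(t)^*U_0(t)f-U(s)^*U_0(s)f\|^2\les s^{-\eta}(\log s)^{1/2}.
$$
Using a countable dense set of $f$, both $U_0(t)^*U(t)$ and its inverse converge strongly, almost surely. The two limits are mutually inverse isometries, so they are unitary.

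For the last assertion, apply Proposition \ref{key} conditionally on $\mc F_T$, to the evolution over $[T,4T]$. The conditional variance of $\psi(4T)$ is at most $\E[\|\Phi(4T)-\Phi(T)\|^2\mid\mc F_T]$, and $\omega(t)\les t^{-1-2\eta}$. By \eqref{cauchy},
$$
\E\int_{2T}^{4T}\la\psi,W(t,\pi x-\sigma B_t)\psi\ra\dd t\les T^{-\eta}(\log T)^{3/2}+T^{-2\eta}+T^{-1}.
$$
This is summable over dyadic $T$.
\end{proof}

\begin{remark}\label{sharp}
Take $N=1$, $d=3$, and a smooth compactly supported static background with a negative eigenvalue. Let $\phi$ be a corresponding eigenfunction. With no moving potential, $f=\phi$, and $W=\la y\ra^{-2}$, the left side of \eqref{decay} is asymptotic to $c\alpha^{-2}\log T$, with $c>0$.

Now add the potential $\la x-B_t\ra^{-2}$. Since $\phi$ decays exponentially,
$$
\|(\la x-B_t\ra^{-2}-\la B_t\ra^{-2})\phi\|\les\la B_t\ra^{-3},
$$
and the time integral of the right side has finite expectation. By Cook's argument, $e^{-i\theta(t)}U(t)^*U_0(t)\phi$ converges almost surely, where $\theta(t)=\int_0^t\la B_s\ra^{-2}\dd s$. But $\theta(t)\to\infty$ by the law of the iterated logarithm. So the wave operator does not exist.
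\end{remark}

\section{Escape from the Coulomb well}\label{S4}

We turn to the Hamiltonian of Theorem \ref{T2}. A parabolic Kepler orbit travels a distance of order $t^{2/3}$. The next proposition says that the electron goes farther.

\begin{proposition}\label{escape}
For $f\in C_0^\infty(\R^3)$ and $\gamma<3/4$,
$$
\lim_{T\to\infty}\frac1T\,\E\int_0^T\|\one_{|x-\alpha B_t|\le T^\gamma}\psi(t)\|^2\dd t=0.
$$
\end{proposition}

The reason is that no single quantum state can be occupied for longer than $O(\log T)$, while the slow states within reach are far fewer than $T$.

Let $\|f\|=1$. In this section constants may depend on $f$, $Z$, and $\alpha$. We work in the frame of the nucleus and set
$$
r=|x|,\qquad \mc U_t=e^{i\alpha B_t\cdot p}U(t),\qquad u(t)=\mc U_tf,\qquad \Gamma_T=\E\int_0^T|u(t)\ra\la u(t)|\dd t.
$$

\begin{lemma}\label{pauli}
For $T\ge2$, $\|\Gamma_T\|\les\log T$.
\end{lemma}
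\begin{proof}
Fix $t$. If $\psi$ solves the equation on $[0,t]$, then $\overline{\psi(t-s,x+\alpha B_t)}$ solves it for the path $B_{t-s}-B_t$, which is again a Brownian motion in $s$. Hence, for $g\in L^2$, $\mc U_t^*g$ has the same law as $\overline{\mc U_t\bar g}$. By Theorem \ref{T1},
\begin{align*}
\la g,\Gamma_Tg\ra=\E\int_0^T|\la\mc U_t\bar g,\bar f\ra|^2\dd t
&\le\|\la x\ra f\|^2\,\E\int_0^T\|\la x\ra^{-1}\mc U_t\bar g\|^2\dd t\\
&\les\|g\|^2\log T.\qedhere
\end{align*}
\end{proof}

Let $F$ be a bounded self-adjoint operator that is also bounded on $H^1$. Then
\be\label{ito}
\E\la u(t),Fu(t)\ra=\la f,Ff\ra+\E\int_0^t\la u(s),(\mc LF)u(s)\ra\dd s,
\ee
where, as a form on $H^1$,
$$
\mc LF=i\big[\tfrac12p^2-Z/r,F\big]+\alpha^2\Big(\sum_{j=1}^3p_jFp_j-\tfrac12p^2F-\tfrac12Fp^2\Big).
$$
Indeed, consider $\Psi(s,b)=\la e^{i\alpha b\cdot p}\psi(s),Fe^{i\alpha b\cdot p}\psi(s)\ra$, which is adapted. By Lemma \ref{A2}, the derivatives $\partial_s\Psi$, $\nabla_b\Psi$, $\nabla_b^2\Psi$ are continuous and have deterministic bounds for $s\le t$. So It\^o's formula applies to $\Psi(s,B_s)$ and gives \eqref{ito}.

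Let $D=\frac12(x\cdot p+p\cdot x)$, and let $\ell$ be the operator equal to the degree on each space of spherical harmonics. We can compute $\mc L$ exactly on functions of these two commuting operators.

Let $\theta$ be bounded and analytic for $|\Im s|<2$. The Mellin transform diagonalizes $D$ and turns multiplication by a power into a complex shift. Hence $\theta(D)$ is bounded on $H^1$, and on that space
\be\label{shift}
|p|\theta(D)=\theta(D-i)|p|,\qquad r^{-1/2}\theta(D)=\theta(D-i/2)r^{-1/2}.
\ee

\begin{lemma}\label{generator}
Let $\theta$ be as above and real on $\R$, and let $\phi$ be a bounded real sequence. Define
\begin{gather*}
\theta^\sharp(s)=\Im\theta(s+i)+\alpha^2\big(\theta(s)-\Re\theta(s+i)\big),\qquad \theta^\flat(s)=2\Im\theta(s+i/2),\\
(\mathsf P\phi)(\ell)=\frac{\ell+1}{2\ell+1}\phi(\ell+1)+\frac\ell{2\ell+1}\phi(\ell-1).
\end{gather*}
Then
\begin{multline*}
\mc L\big(\phi(\ell)\theta(D)\big)=|p|\Big(\phi(\ell)\theta^\sharp(D)+\alpha^2(\mathsf P\phi-\phi)(\ell)\,\theta(D)\Big)|p|\\
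-Zr^{-1/2}\phi(\ell)\theta^\flat(D)r^{-1/2}.
\end{multline*}
\end{lemma}
\begin{proof}
By \eqref{shift}, $p^2\theta(D)=|p|\theta(D-i)|p|$ and $r^{-1}\theta(D)=r^{-1/2}\theta(D-i/2)r^{-1/2}$. Taking adjoints gives the products in the opposite order. The operator $\ell$ commutes with $|p|$ and $r$.

For the remaining term write $p_j=|p|n_j$. The $n_j$ commute with $D$. The projection onto harmonics of degree $\ell$ has kernel $(2\ell+1)P_\ell(n\cdot n')/(4\pi)$. The Legendre recursion $(2\ell+1)sP_\ell(s)=(\ell+1)P_{\ell+1}(s)+\ell P_{\ell-1}(s)$ therefore gives $\sum_jn_j\phi(\ell)n_j=(\mathsf P\phi)(\ell)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{escape}]
Choose $\mu$ with $\max(1/3,2\gamma-1)<\mu<1/2$. For large $T$ let
$$
M=T^\mu,\quad \theta(s)=\frac12+\frac1\pi\arctan\frac sM,\quad w(s)=\frac M{M+is},\quad k=|w|^2=\pi M\theta'.
$$
For $|y|\le1$, we have $\theta'(s+iy)=\theta'(s)(1+O(1/M))$ uniformly in $s\in\R$, and likewise for $w$. Hence, for large $T$,
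\be\label{compare}
\tfrac12\theta'\le\theta^\sharp,\ \theta^\flat\le2\theta'.
\ee
Let $v=w(D)u$. By \eqref{shift}, $\|pv\|$ is comparable to $\|k(D)^{1/2}|p|u\|$, and $\|r^{-1/2}v\|$ is comparable to $\|k(D)^{1/2}r^{-1/2}u\|$. The quantities
$$
\mc K=\E\int_0^T\|pv\|^2\dd t,\qquad \mc P=\E\int_0^T\|r^{-1/2}v\|^2\dd t
$$
are finite by Lemma \ref{A2}.

\emph{Step 1: the energy of $v$.} Apply \eqref{ito} to $F=\theta(D)$, which lies between $0$ and $1$. By Lemma \ref{generator} and \eqref{compare},
\be\label{virial}
\mc K\les M+\mc P.
\ee
The Lieb--Thirring inequality \cite{LT} states that a positive trace class operator $\Gamma$ on $L^2(\R^3)$ with density $\varrho$ satisfies $\int\varrho^{5/3}\les\|\Gamma\|^{2/3}\tr(p^2\Gamma)$. Apply it to $\Gamma=w(D)\Gamma_Tw(D)^*$. By Lemma \ref{pauli},
$$
\int\varrho^{5/3}\les\mc K(\log T)^{2/3},\qquad \int\varrho\le T.
$$
For every $R>0$ we have $\mc P=\int\varrho/r\les R^{1/5}\|\varrho\|_{L^{5/3}}+T/R$. Optimizing in $R$ gives
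$$
\mc P\les\mc K^{1/2}T^{1/6}(\log T)^{1/3}.
$$
Since $\mu>1/3$, this and \eqref{virial} imply
\be\label{KP}
\mc K\les M,\qquad \mc P=o(M).
\ee

\emph{Step 2: slow states have small angular momentum.} Let
$$
\phi(\ell)=\min\big(T^{-1/2}\ell(\ell+1),1\big).
$$
The averaging operator $\mathsf P$ takes $\ell(\ell+1)$ to $\ell(\ell+1)+2$. By concavity, $\mathsf P\phi-\phi\le2T^{-1/2}$.

Fix $K\ge1$ and let $\theta_K(s)=\theta(s+KM)$. Then \eqref{compare} also holds for $\theta_K$, and
$$
0\le\theta_K-\theta\le C_Kk,\qquad \theta_K'\le C_Kk/M.
$$
Consider $F=1-\phi(\ell)\theta(D)-(1-\phi(\ell))\theta_K(D)$. By Lemma \ref{generator}, the part of $\mc LF$ between the two factors $|p|$ is
$$
-\phi\theta^\sharp-(1-\phi)\theta_K^\sharp+\alpha^2(\mathsf P\phi-\phi)(\theta_K-\theta)\le C_KT^{-1/2}k.
$$
Thus
$$
\mc LF\le C_K\big(T^{-1/2}|p|k(D)|p|+M^{-1}r^{-1/2}k(D)r^{-1/2}\big).
$$
By \eqref{ito}, \eqref{KP}, and $\mu<1/2$, we get $\E\la u(t),Fu(t)\ra\le\la f,Ff\ra+o(1)$ uniformly for $t\le T$. As $T\to\infty$, $F$ converges strongly to the constant $\frac12-\frac1\pi\arctan K\le1/K$. Therefore
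\be\label{F}
\limsup_{T\to\infty}\frac1T\tr(F\Gamma_T)\le\frac1K.
\ee

\emph{Step 3: counting states.} We have
\be\label{rest}
1-\theta(D)=F+(1-\phi(\ell))(\theta_K-\theta)(D)\le F+C_K\one_{\ell\le T^{1/4}}k(D).
\ee
Let $\chi=\one_{1\le r\le T^{14}}$. By Lemma \ref{moment} with $\delta=1/2$, $\E\la u(t),r^{1/2}u(t)\ra\les T^6$ for $t\le T$. Together with Theorem \ref{T1}, this gives $\tr((1-\chi)\Gamma_T)\les\log T$.

On each spherical harmonic, $D$ is unitarily equivalent to $-i\,d/d(\log r)$. There are $O(T^{1/2})$ harmonics with $\ell\le T^{1/4}$, and $\int k=\pi M$. Hence
$$
\|\one_{\ell\le T^{1/4}}w(D)\chi\|_{\HS}^2\les T^{1/2}M\log T.
$$
Splitting $u=\chi u+(1-\chi)u$ and using Lemma \ref{pauli}, we obtain
$$
\tr\big(\one_{\ell\le T^{1/4}}k(D)\Gamma_T\big)\les T^{1/2+\mu}(\log T)^2=o(T).
$$
Since $K$ is arbitrary, \eqref{F} and \eqref{rest} give $\tr((1-\theta(D))\Gamma_T)=o(T)$. As $k\les1-\theta$, it follows that $\E\int_0^T\|v\|^2\dd t=o(T)$.

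Finally, $u-v=iM^{-1}Dv$, and $\|r^{-1}Dv\|\le4\|pv\|$ by Hardy's inequality. By \eqref{KP},
$$
\E\int_0^T\|\one_{r\le T^\gamma}(u-v)\|^2\dd t\les T^{2\gamma}M^{-2}\mc K\les T^{2\gamma-\mu}=o(T).
$$
The last two estimates prove the proposition.
\end{proof}

\section{Dollard wave operators for sample paths}\label{S5}

What remains is deterministic: any part of the solution that gets beyond the scale $t^{2/3}$ scatters.

\begin{proposition}\label{det}
Let $b:[0,\infty)\to\R^3$ be continuous, with $|b(t)|\les\la t\ra^{3/5}$. Let $U$ be the propagator of $-\frac12\Delta+V(x-b(t))$, where $V(x)=-Z/|x|$. Then the strong limit $\Omega=\lim_{t\to\infty}U(t)^*U_D(t)$ exists. If $f\perp\Ran\Omega$, then
$$
\lim_{t\to\infty}\|\one_{|x|\ge t^\gamma}U(t)f\|=0\qquad\text{for every }\gamma>2/3.
$$
\end{proposition}
\begin{proof}
Let $\tilde V(t,x)=V(x-b(t))\one_{|x-b(t)|\ge\la t\ra^{-4}}$, with propagator $\tilde U$. The part removed has $L^2$ norm $O(\la t\ra^{-2})$. By Lemma \ref{A1} on unit intervals, $\tilde U(t)^*U(t)$ converges in norm to a unitary operator. So it suffices to prove the proposition for $\tilde U$, which we rename $U$. The gain is that $|\tilde V|\les\la t\ra^4$.

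Fix a smooth nondecreasing $\chi$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\emph{Step 1: ballistic solutions.} For $c>0$ let
$$
V_c(t,x)=V(x-b(t))\,\chi\big(2|x|/(ct)-1\big).
$$
For $t\ge t_c$, with $t_c$ large, $V_c$ equals $\tilde V$ on $|x|\ge ct$, and
\be\label{Vc}
|\partial_x^jV_c|\les t^{-1-|j|},\qquad |V_c(t,t\xi)-V(t\xi)|\les t^{-7/5}\quad\text{for }|\xi|\ge c.
\ee
Put $J=x-tp$. The components of $x_s=tp+sJ$ commute, and
$$
\partial_sV_c(t,x_s)=\nabla V_c(t,x_s)\cdot J+\tfrac{it}2\Delta V_c(t,x_s).
$$
Integrating over $0\le s\le1$,
\be\label{bch}
\|(V_c(t,x)-V_c(t,tp))g\|\les t^{-2}(\|Jg\|+\|g\|).
\ee

Let $\hat g\in C_0^\infty$ be supported in $|\xi|\ge2c$. Then $\|JU_D(t)g\|\les\log t$, and $\|\one_{|x|\le ct}U_D(t)g\|=O(t^{-\infty})$ by nonstationary phase. By \eqref{Vc} and \eqref{bch}, $\|(\tilde V(t,x)-V(tp))U_D(t)g\|$ is integrable. Thus $\Omega$ exists, by Cook's argument. It is an isometry, and $f\in\Ran\Omega$ exactly when $U_D(t)^*U(t)f$ converges.

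We claim that $f\in\Ran\Omega$ if, for some $c>0$,
\be\label{ballistic}
\|\one_{|x|\le ct}U(t)f\|+\|\one_{|p|\le c}U(t)f\|=O(t^{-\infty}).
\ee
Let $U_c(t)$ be the propagator for $V_c$, started at $t_c$, and let
$$
U_c^D(t)=\exp\Big(-itp^2/2-i\int_{t_c}^tV_c(s,sp)\dd s\Big).
$$
By \eqref{ballistic} and Cook's argument, $U_c(t)^*U(t)f$ converges. The Heisenberg derivative of $J$ under $U_c$ is $t\nabla V_c=O(1/t)$, so $\|JU_c(t)g\|\les\log t$ for Schwartz $g$. By \eqref{bch}, $U_c^D(t)^*U_c(t)$ converges strongly. Hence $U_c^D(t)^*U(t)f$ converges, and by \eqref{ballistic} its limit has frequencies in $|\xi|\ge c$. On such vectors $U_D(t)^*U_c^D(t)$ converges, by \eqref{Vc}. This proves the claim.

\emph{Step 2: one dyadic interval.} Fix $2/3<\beta<\gamma<1$ and a unit vector $e$. Write $X=e\cdot x$ and $P=e\cdot p$. For large $T$ and $0\le t\le2T$ let
$$
R=T^\beta,\qquad V^T(t,x)=V(x-b(t))\,\chi(|x|/R-1).
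$$
Then $V^T=\tilde V$ for $|x|\ge2R$, and $|\partial_x^jV^T|\les R^{-1-|j|}$. Let $U^T$ be the propagator for $V^T$ from time $T$ to time $T+\tau$, where $|\tau|\le T$. All estimates below are uniform in $\tau$ and in the real parameters $a$ and $\lambda$.

Let $(\Xi',\Xi)$ be either $(X,X+\tau P)$ or $(TP,TP)$. We show that
\be\label{band}
\|\one_{\Xi'\le a-R}\,U^T\,\one_{\Xi\ge a}\|=O(T^{-\infty}).
\ee
By Galilean covariance, $K(\theta)=e^{i\theta\Xi'}U^Te^{-i\theta\Xi}$ is the propagator for the potential $V^T(t,x+\theta\kappa(t)e)$. Here $\kappa(t)=T+\tau-t$ in the first case and $\kappa(t)=T$ in the second. For $j\ge1$, the $j$-th derivative of this potential in $\theta$ has $L^1_tL^\infty_x$ norm $\les(T/R)^{j+1}\le(T/R)^{2j}$. Duhamel's formula and induction give $\|K^{(j)}(\theta)\|\le C_j(T/R)^{2j}$.

Take a Schwartz function $\varphi$ such that $\int\varphi(\theta)e^{i\theta s}\dd\theta$ equals $1$ near $s=0$ and is supported in $(-1,1)$. Let $\tilde K=\int\varphi(\theta)K(\theta/R)\dd\theta$. The support condition gives $\one_{\Xi'\le a-R}\tilde K\one_{\Xi\ge a}=0$. Taylor's formula gives $\|\tilde K-U^T\|\le C_j(T^2/R^3)^j$ for all $j$. Since $\beta>2/3$, \eqref{band} follows.

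Define outgoing and incoming cutoffs by
$$
Q^+(T,a,\lambda)=\chi\big(T(P-\lambda)/R\big)\one_{X\ge a},\qquad Q^-=\one_{X\ge a}-Q^+.
$$
For $0\le\tau\le T$,
\be\label{free}
\|\one_{X+\tau P\le a+\tau\lambda-R}\,Q^+\|=O(T^{-\infty}).
\ee
To check this, reduce to $a=\lambda=0$, use $X+\tau P=e^{i\tau P^2/2}Xe^{-i\tau P^2/2}$, and rescale $X$ by $R$. With $h=T/R^2=T^{1-2\beta}$, the norm is then at most the $L^1(y\le-1)$ norm of
$$
\frac1{2\pi h}\int e^{i(y\eta-\tau\eta^2/(2T))/h}\chi(\eta)\dd\eta.
$$
On the support of $\chi$ the derivative of the phase has modulus $(|y|+\tau\eta/T)/h$. Integrating by parts $j$ times bounds the expression by $C_jh^{j-1}|y|^{-j}$, which proves \eqref{free}.

Assume $a\ge4R$ and $\lambda\ge0$. By \eqref{band} and \eqref{free}, for $0\le\tau\le T$,
\be\label{out}
\|\one_{X\le a+\tau\lambda-2R}\,U^TQ^+\|+\|\one_{P\le\lambda-R/T}\,U^TQ^+\|=O(T^{-\infty}).
\ee
In particular $(\tilde V-V^T)U^TQ^+=O(T^{-\infty})$. By Duhamel's formula, \eqref{out} also holds with $U(T+\tau,T)$ in place of $U^T$.

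The range of $Q^-$ has $P\le\lambda+R/T$. The same argument, run backward for $-T\le\tau\le0$, shows that if $\lambda\ge0$ and $a-T\lambda\ge5R$, then
\be\label{in}
\|\one_{X\le a-T\lambda-3R}\,U(T)^*Q^-\|=O(T^{-\infty}).
\ee

\emph{Step 3: iteration.} For large $s$ set $T_j=2^js$, $a_0=s^\gamma$, $\lambda_0=s^{\gamma-1}/2$, and
$$
\lambda_{j+1}=\lambda_j-2T_j^{\beta-1},\qquad a_{j+1}=a_j+T_j\lambda_{j+1},\qquad Q_j^\pm=Q^\pm(T_j,a_j,\lambda_j).
$$
Let $c=s^{\gamma-1}/8$. Since $\beta<\gamma$, for large $s$ we have $\lambda_j\ge2c$ and $a_j\ge2cT_j\ge4T_j^\beta$ for all $j$.

Given $\|g\|\le1$, put $\phi_0=Q_0^+g$ and $\phi_{j+1}=Q_{j+1}^+U(T_{j+1},T_j)\phi_j$. By \eqref{out} with $\tau=T=T_j$,
$$
\|\phi_{j+1}-U(T_{j+1},T_j)\phi_j\|=O(T_j^{-\infty}).
$$
So $U(T_j)^*\phi_j$ converges to some $f_s$, and $\|U(T_j)f_s-\phi_j\|=O(T_j^{-\infty})$ uniformly in $s$ and $g$. Applying \eqref{out} on each $[T_j,T_{j+1}]$ shows that $f_s$ satisfies \eqref{ballistic}. Therefore $U(s)^*Q_0^+g$ lies within $O(s^{-\infty})$ of $\Ran\Omega$.

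Let $f\perp\Ran\Omega$ with $\|f\|=1$, and take $g=U(s)f$. By the above and \eqref{in},
$$
\|\one_{X\ge s^\gamma}U(s)f\|^2=\la f,U(s)^*(Q_0^++Q_0^-)g\ra\le O(s^{-\infty})+\|\one_{X\ge s^\gamma/4}f\|.
$$
This tends to zero. The six directions $e$ along the coordinate axes cover $|x|\ge\sqrt3s^\gamma$, and $\gamma\in(2/3,1)$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Fix $2/3<\gamma'<\gamma<3/4$. Apply Proposition \ref{escape} to a countable set of data dense in $L^2$. By a diagonal argument there is a sequence $T_j\to\infty$ such that, almost surely,
$$
\frac1{T_j}\int_0^{T_j}\|\one_{|x-\alpha B_t|\le T_j^\gamma}U(t)f\|^2\dd t\to0
$$
for all $f$ in that set. By unitarity this then holds for all $f\in L^2$.

Almost surely, $b=\alpha B$ also satisfies the hypothesis of Proposition \ref{det}. Fix a path with both properties and let $f\perp\Ran\Omega$. By Proposition \ref{det} with exponent $\gamma'$, the averages above tend to $\|f\|^2$. Hence $f=0$. The isometry $\Omega$ is onto, so it is unitary.
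\end{proof}

\appendix
\section{Propagators}

Let $r=2q/(q-1)$ and $a=4q/d>2$. For a coordinate map $\pi$, let $L^r_\pi$ be the space of functions that are $L^r$ in $\pi x$ with values in $L^2(\ker\pi)$. For an interval $I$ define
$$
\|u\|_{X(I)}=\|u\|_{C(I;L^2)}+\sum_\pi\|u\|_{L^a(I;L^r_\pi)}.
$$
We use two results of Yajima \cite{Yaj1}. First, the free $N$-particle flow maps $L^2$ to $X(I)$, and its Duhamel operator maps $L^1(I;L^2)$ and each $L^{a'}(I;L^{r'}_\pi)$ to $X(I)$. Second, for real $v_k\in L^\infty_tY$, the potential $v=\sum_kv_k(t,\pi_kx)$ generates a unique unitary propagator whose solutions lie in $X(I)$ for every compact $I$.

By H\"older's inequality, for $|I|\le1$,
\be\label{holder}
\int_I\!\int|w(t,\pi x)|\,|u|\,|u'|\dd x\dd t\les|I|^{1-d/(2q)}\sup_{t\in I}\|w(t)\|_Y\,\|u\|_{X(I)}\|u'\|_{X(I)}.
\ee
In the same way, $wu$ is bounded in $L^1(I;L^2)+L^{a'}(I;L^{r'}_\pi)$ by the right side without its last factor. If $u$ and $u'$ are solutions for the potentials $v$ and $v'$, then mollifying in $x$ and using \eqref{holder} gives
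\be\label{pair}
\la u'(t),u(t)\ra-\la u'(s),u(s)\ra=-i\int_s^t\la u',(v-v')u\ra\dd\tau.
\ee

\begin{lemma}\label{A1}
Let $u,u'$ be solutions for $v,v'$ with $u(s)=u'(s)=f$. Let $T\ge1$ and
$$
\eta=\sum_k\sup_{s\le t\le s+T}\|v_k(t)-v_k'(t)\|_Y.
$$
For $I\subset[s,s+T]$ with $|I|\le1$,
$$
\|u\|_{X(I)}\le C\|f\|,\qquad \|u-u'\|_{X(I)}\le CT\eta\|f\|.
$$
The constant depends on the potentials only through a bound for their $L^\infty_tY$ norms.
\end{lemma}
\begin{proof}
On short intervals the potential term in Duhamel's formula can be absorbed, thanks to the power of $|I|$ in \eqref{holder}. Together with unitarity, this proves the first bound.

Apply \eqref{pair} to $u$ and to the $v'$-solution with arbitrary data at time $t\le s+T$. By \eqref{holder} and the first bound, $\|u(t)-u'(t)\|\les T\eta\|f\|$. The difference $u-u'$ solves the equation with potential $v$ and source $(v-v')u'$. The same absorption argument upgrades this estimate to $X(I)$.
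\end{proof}

In particular, $U(t)$ depends continuously on the path over $[0,t]$, so it is adapted.

\begin{lemma}\label{A2}
Let $V=-Z/|x-b(t)|$ on $\R^3$, with $b$ continuous. If $f\in H^1$, then $\psi\in C_tH^1\cap C^1_tH^{-1}$ and $\|\psi(t)\|_{H^1}\le Ce^{Ct}\|f\|_{H^1}$, with $C$ independent of $b$.
\end{lemma}
\begin{proof}
Here $(a,r)=(8/3,4)$. Uniformly in $t$, $\nabla V\in L^{4/3}+L^\infty$. Since $W^{1,4}(\R^3)\subset L^\infty$, for $|I|\le1$
$$
\|(\nabla V)u\|_{L^{8/5}_tL^{4/3}_x+L^1_tL^2_x}\les|I|^{1/4}\big(\|u\|_{X(I)}+\|\nabla u\|_{X(I)}\big).
$$
The terms $Vu$ and $V\nabla u$ obey the same bound. So Duhamel's map is a contraction in the norm $\|u\|_{X(I)}+\|\nabla u\|_{X(I)}$, on intervals whose length depends only on $Z$. Iterating gives the $H^1$ statements. The equation and Hardy's inequality then give $\psi\in C^1_tH^{-1}$.
\end{proof}

\end{document}
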